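\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\e}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Homogenization of the Dirichlet problem in rough domains]{Homogenization of the Dirichlet problem in rough domains: a necessary and sufficient condition}
\author{Claude}
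\date{Autonomous unpublished manuscript}
\keywords{Homogenization, Dirichlet problem, boundary layer, harmonic measure, fractal boundary, Fourier analysis}

\begin{document}

\begin{abstract}
Among all bounded domains with the capacity density condition, we characterize those in which the Dirichlet problem with periodically oscillating coefficients and boundary data homogenizes. The condition is that the domain, viewed at scale $r$ from the point where Brownian motion first comes within distance $r$ of the boundary, converges in law as $r\to0$. If it holds, solutions converge for all bounded measurable coefficients and all continuous data, provided the dual lattice avoids countably many directions. If it fails, then for every lattice there are smooth coefficients and data for which the solutions have no limit. As applications, homogenization fails in the von Koch snowflake, and it holds outside a non-flat self-similar Cantor set exactly when the contraction ratios are non-arithmetic.
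\end{abstract}

\maketitle

\section{Introduction and Main Results}

The error in the two-scale expansion of a periodic elliptic problem is governed by a boundary layer, which solves a Dirichlet problem whose data oscillate on the same scale as the coefficients \cite{BLP}. The boundary cuts the periodic structure in an incommensurate way. Whether this problem has a limit at all is therefore a question about the geometry of the domain.

G\'erard-Varet and Masmoudi proved convergence in smooth uniformly convex domains \cite{GM1}, and they treated convex polygons with Diophantine normals in \cite{GM2}. For non-oscillating operators, Aleksanyan, Shahgholian and Sj\"olin obtained rates by Fourier analysis in strictly convex domains \cite{ASS1,ASS2} and in convex polyhedra \cite{ASS3}. Nearly optimal rates for oscillating operators are due to Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} and to Shen and Zhuge \cite{SZ1,SZ2}. Zhuge \cite{Zh} treated smooth domains of finite type.

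The closest result to ours is that of Kim, Lee and Shahgholian \cite{KLS}. They proved convergence for sufficiently smooth coefficients in $C^{1,\mu}$ domains whose points with rational normal form a null set. See \cite{Fe} for equations in non-divergence form, \cite{Pr,FZ} for the half-space problem, and \cite{Ha} for rough domains with non-oscillating data.

All the cited results on oscillating data use a normal vector at almost every boundary point. The last section of \cite{ASS3} asks how far the assumptions on the domain can be relaxed. Here we give a necessary and sufficient condition for convergence, in a class of domains whose boundaries need not have a normal anywhere.

Let $D\subset\R^d$, $d\ge2$, be a bounded domain. We consider the scalar problem
\begin{equation}\label{problem}
\begin{cases}
\cL_\e u_\e:=-\operatorname{div}[A(x/\e)\nabla u_\e]=0&\text{in }D,\\
u_\e(x)=g(x,x/\e)&\text{on }\partial D.
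\end{cases}
\end{equation}

\subsection{Standing Assumptions}
\begin{itemize}
\item[(i)] (Periodicity) $A$ and $g(x,\cdot)$ are periodic with respect to a lattice $\Lambda$ of full rank. We write $\T=\R^d/\Lambda$, and $\Lambda^*$ for the dual lattice.
\item[(ii)] (Ellipticity) $A$ is real and measurable, not necessarily symmetric, with $A\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A|\le\lambda^{-1}$ for some $\lambda>0$.
\item[(iii)] (Normalization) The homogenized matrix $\widehat A$ satisfies $\widehat A+\widehat A^T=2I$.
\item[(iv)] (Capacity density) For some $\kappa>0$, the set $K=D^c$ satisfies
\begin{equation}\label{cdc}
\operatorname{cap}\big(K\cap\overline B(\xi,r),B(\xi,2r)\big)\ge\kappa r^{d-2},\qquad \xi\in K,\ r>0.
\end{equation}
\item[(v)] (Data) $g$ is real and continuous on $\overline D\times\T$.
\end{itemize}
Assumption (iii) says that the homogenized operator is $-\Delta$. It can always be arranged by a linear change of variables, which is why we allow general lattices. Assumption (iv) holds for Lipschitz and NTA domains, for domains with Ahlfors regular boundary of dimension greater than $d-2$, and for every bounded simply connected planar domain.

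Let $X$ be Brownian motion, with law $\PP_y$ when started at $y$. For a closed set $K$ we write $\delta=\delta_K$ for the distance to $K$, and $\tau=\tau(K)$ for the hitting time of $K$. The law of $X_\tau$ is the harmonic measure $\omega^y_K$. For $0<r\le\delta(y)$ we set
$$
T_r=\inf\{t:\delta(X_t)\le r\},\qquad S_r=\frac{K-X_{T_r}}{r}.
$$
When no set is specified, $K=D^c$. We call the random closed set $S_r$ the \emph{scenery} at scale $r$. It lies at distance one from the origin. Its law is the image of the harmonic measure of $\{\delta>r\}$ under the map $y\mapsto(K-y)/r$.

\begin{definition}
Let $\cC$ be the uniformly closed algebra generated by the constants and the functions $K\mapsto\dist(\Gamma,K)$, where $\Gamma$ runs over the compact connected sets containing the origin. We say that \emph{the scenery of $D$ converges} if $\lim_{r\to0}\E_xF(S_r)$ exists for all $x\in D$ and $F\in\cC$.
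\end{definition}

This is convergence in law of the domains $(D-X_{T_r})/r$ in the Carath\'eodory kernel topology. It involves neither $A$, $g$ nor $\Lambda$.

We say that $\Lambda$ \emph{avoids} a set $\cN\subset\Sp$ if $k/|k|\notin\cN$ for all nonzero $k\in\Lambda^*$. If $\cN$ is a null set, almost every rotation of any given lattice avoids it.

The limit is described by a cell problem. For $g=g(y)$, let $u_K$ be the bounded solution of $\cL_1u_K=0$ in $K^c$ with $u_K=g$ on $K$, and put
$$
U(K,z)=u_{K+z}(z),\qquad \overline U(K)=\frac1{|\T|}\int_\T U(K,z)\,dz .
$$
Our main result is the following.

\begin{theorem}[\textbf{Criterion for homogenization}]\label{T1}
Under the Standing Assumptions the following are equivalent.
\begin{itemize}
\item[(a)] The scenery of $D$ converges.
\item[(b)] There is a lattice such that $\lim_{\e\to0}u_\e(x)$ exists for every $x\in D$, every smooth symmetric $A$ and every smooth $g=g(y)$.
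\item[(c)] There is a countable set $\cN\subset\Sp$ such that, for every lattice avoiding $\cN$ and all $A$ and $g$, the solutions $u_\e$ converge locally uniformly in $D$ to a harmonic function $u_0$.
\end{itemize}
In \textup{(c)}, for $g=g(y)$, the limit is
\begin{equation}\label{limit}
u_0(x)=\lim_{M\to\infty}\lim_{r\to0}\E_x\overline U(MS_r).
\end{equation}
\end{theorem}

The $u_\e$ are bounded, so the convergence in (c) also holds in $L^p(D)$ for $p<\infty$. For $d\ge3$ the scenery describes $u_\e$ whether or not it converges.

\begin{theorem}[\textbf{Asymptotics in every domain}]\label{T2}
Let $d\ge3$. There is a null set $\cN\subset\Sp$, depending only on $D$, such that for every lattice avoiding $\cN$, all $A$, all $g=g(y)$, $x\in D$ and $M\ge1$,
\begin{equation}\label{asym}
\limsup_{\e\to0}\big|u_\e(x)-\E_x\overline U(MS_{M\e})\big|\le C\|g\|_\infty M^{-\beta}.
\end{equation}
Here $C$ and $\beta>0$ depend only on $d,\lambda,\kappa,\Lambda$.
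\end{theorem}

The next result recovers the classical form of the limit. For $n\in\Sp$ let $H_n=\{y:y\cdot n\ge1\}$. For $\xi\in\partial D$ put $\overline g(\xi,n)=\lim_{M\to\infty}\overline U(MH_n)$, computed with the data $g(\xi,\cdot)$. We shall see that this limit exists, and that for irrational $n$ it is the usual boundary layer tail.

\begin{theorem}[\textbf{Boundaries with tangent planes}]\label{T3}
Suppose that for harmonic-measure-almost every $\xi\in\partial D$ the sets $(D^c-\xi)/r$ converge, as $r\to0$, to a half-space $\{y\cdot n(\xi)\ge0\}$. Then the scenery converges. If moreover the set where $n(\xi)$ is parallel to a nonzero vector of $\Lambda^*$ has harmonic measure zero, then
$$
u_\e(x)\to\int_{\partial D}\overline g(\xi,n(\xi))\,d\omega^x(\xi)\quad\text{locally uniformly in }D.
$$
\end{theorem}

This applies to Lipschitz and chord-arc domains \cite{DJ}, and to the interior of any rectifiable Jordan curve.

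Without tangents, both alternatives of Theorem \ref{T1} occur. Let $B$ be an open ball. Let $\phi_i(y)=e^{-t_i}y+b_i$, $t_i>0$, be finitely many maps such that the sets $\phi_i(\overline B)$ are disjoint subsets of $B$. Assume that their attractor $E$ has dimension greater than $d-2$ and lies in no hyperplane. Then $B\setminus E$ is a domain satisfying (iv). Let $\mathbb G$ be the closed subgroup of $\R$ generated by the $t_i$.

\begin{theorem}[\textbf{Fractal boundaries}]\label{T4}\leavevmode
\begin{itemize}
\item[(a)] If $D=B\setminus E$ and $\mathbb G=\R$, then $u_\e$ converges for every lattice and all $A$, $g$. The homogenized boundary value is $\overline g(\xi,n(\xi))$ on $\partial B$ and $\int_\T g(\xi,y)\,d\nu(y)$ on $E$, where the probability measure $\nu$ depends only on $A$ and $E$.
\item[(b)] If $D=B\setminus E$ and $\mathbb G\ne\R$, or if $D$ is the von Koch snowflake, then for every lattice and every $x\in D$ there are a smooth symmetric $A$ and a smooth $g=g(y)$ such that $u_\e(x)$ has no limit.
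\item[(c)] If $D=B\setminus E$, $\mathbb G\ne\R$ and $d\ge3$, then for almost every rotation of any lattice, all $A$, all $g=g(y)$ and $x\in D$, there is a continuous $\mathbb G$-periodic function $P$ with $u_\e(x)-P(\log\e)\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
The failure in (b) is not a resonance between the lattice and the boundary. The proof shows that it persists after averaging over all translations of $(A,g)$. For $A=I$ that average is simply the mean of $g$, so the obstruction comes from the oscillation of the coefficients.
\end{remark}

\begin{remark}
Our results concern scalar equations and give no rate in $\e$. They do not contain the rates or the results for systems quoted above.
\end{remark}

The main step is the implication (b)$\Rightarrow$(a), which is an inverse problem: the law of the scenery has to be read off from solutions of \eqref{problem}. We use media obtained from the Laplacian by a change of variables inside sparse cells. As in Tartar's observation on the conductivity problem \cite{KV}, such a cell is invisible unless it meets $D^c$. A random change of variables then scatters any piece of $D^c$ through the cell and makes the cell absorbing, by the ``crushed ice'' effect \cite{RT}. The cell thus detects whether a given connected set meets $D^c$.

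The notion of scenery is borrowed from fractal geometry; see \cite{Ho}. That equidistribution of scales forces Fourier decay is known for self-similar and self-conformal measures \cite{LS,ARW}, and Lemma \ref{L-res} adapts this idea. The arithmetic dichotomy is familiar from renewal theory \cite{La}, and our proof of it uses the argument of Choquet and Deny \cite{CD}.

\subsection{Preliminaries}
Let $\cK$ be the class of nonempty closed sets satisfying \eqref{cdc}. We write $K_j\to K$ if $\delta_{K_j}\to\delta_K$ locally uniformly. Capacity is upper semicontinuous, so $\cK_t=\{K\in\cK:\delta_K(0)=t\}$ is compact and metrizable. The neighbourhoods $\{\delta_K\le s\}$ satisfy \eqref{cdc} with a constant depending only on $d$ and $\kappa$. Bi-Lipschitz images of $K$ satisfy it with a constant depending also on the map.

For $p\notin K$ let $[K]_p$ be the component of $K^c$ containing $p$. The generators of $\cC$ depend only on $[K]_0$, and they determine it. By the Stone--Weierstrass theorem, $\cC$ therefore consists of all continuous functions on $\cK_1$ that depend only on $[K]_0$.

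We use Maz'ya's boundary estimate \cite[Theorem 6.18]{HKM}. Let $K\in\cK$ and $\xi\in K$. If $u$ is continuous on $\overline B(\xi,R)$ and solves $\cL_\e u=0$ in $B(\xi,R)\setminus K$, then
\begin{equation}\label{mazya}
|u(y)-u(\xi)|\le\osc_{K\cap\overline B(\xi,R)}u+C\Big(\frac{|y-\xi|}R\Big)^\alpha\sup_{B(\xi,R)}|u|,\qquad y\in B(\xi,R).
\end{equation}
Here $C$ and $\alpha\in(0,1)$ depend only on $d,\lambda,\kappa$. We let $C$ increase and $\alpha$ decrease from line to line. For the Laplacian, \eqref{mazya} gives
\begin{equation}\label{escape}
\PP_y\big(X\text{ leaves }B(y,R)\text{ by time }\tau\big)\le C(\delta(y)/R)^\alpha .
\end{equation}
In particular $\tau<\infty$ almost surely.

\begin{lem}\label{L-stab}
Let $f$ be bounded and uniformly continuous on $\R^d$. For $K\in\cK$ there is a unique bounded continuous function $u_K$ with $\cL_1u_K=0$ in $K^c$ and $u_K=f$ on $K$. The value $u_K(y)$ is continuous in $(K,y)$, and for $y\notin K$ it depends on $K$ only through $[K]_y$.
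\end{lem}

\begin{proof}
Letting $R\to\infty$ in \eqref{mazya} gives uniqueness in each component. Solutions in the sets $B(0,R)\setminus K$ are equicontinuous, uniformly in $K$ and $R$, by \eqref{mazya} and the De Giorgi--Nash estimate. This gives existence. It also shows that if $K_j\to K$, every limit point of $u_{K_j}$ solves the problem for $K$.
\end{proof}

Thus $U$ is continuous, and $\omega^y_K$ depends weakly continuously on $(K,y)$. Applying the latter fact to the sets $\{\delta_K\le s\}$, we see that the law of $X_{T_s}$ is also continuous in $(K,y)$.

For $L>0$ let $\mathcal S_L$ be the set of $z\in\R^d$ such that $|z-X_t|\le L$ and $\delta(X_t)\le2L$ for some $t\le\tau$.

\begin{lem}\label{L-cover}
Let $K\in\cK$, $y\in\R^d$ and $L,R>0$. The set $\{X_t:t\le\tau,\ \delta(X_t)\le L\}$ is covered by a random number of balls of radius $CL$, and this number has expectation at most $2$. Moreover,
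\begin{equation}\label{time}
\E_y\int_0^\tau\one_{\{\delta(X_t)\le L\}}\,dt\le CL^2,
\end{equation}
\begin{equation}\label{sausage}
\E_y|\mathcal S_L|\le CL^d,\qquad \E_y|\mathcal S_L\setminus B(y,R+L)|\le CL^d(\delta(y)/R)^\alpha .
\end{equation}
\end{lem}

\begin{proof}
Wait until $\delta\le L$, then until the path has moved a distance $C_0L$, and repeat. If $C_0$ is large, \eqref{escape} shows that each round contains the time $\tau$ with conditional probability at least $1/2$. Each move lasts $CL^2$ on average. This proves the covering statement, \eqref{time}, and the first bound in \eqref{sausage}. For the second, use the strong Markov property at the exit time from $B(y,R)$, together with \eqref{escape}.
\end{proof}

\begin{lem}\label{L-scale}
Let $F\in\cC$ and $a>0$. There is a function $\varpi$ with $\varpi(0+)=0$ such that
$$
\E_y\big|F(S_s)e^{i\zeta\cdot X_{T_s}}-F(S_t)e^{i\zeta\cdot X_{T_t}}\big|\le\varpi(\eta)
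$$
whenever $K\in\cK$, $s\le t\le(1+\eta)s$, $t\le\delta(y)$ and $|\zeta|s\le a$.
\end{lem}

\begin{proof}
Apply \eqref{escape} to the set $\{\delta\le s\}$, starting from $X_{T_t}$. Outside an event of probability $C\eta^{\alpha/2}$ we get $|X_{T_s}-X_{T_t}|\le s\sqrt\eta$. Then $S_s$ is a translate of $(t/s)S_t$ by a vector of length at most $\sqrt\eta$. Now use the uniform continuity of $F$ on $\cK_1$.
\end{proof}

\subsection{The Fourier transform of the exit distribution}
We call $n\in\Sp$ \emph{nonresonant at} $x\in D$ if, for every $F\in\cC$ and every positive multiple $\xi$ of $n$,
$$
I(r):=\E_x\big[F(S_r)\,e^{i\xi\cdot X_{T_r}/r}\big]\to0\quad\text{as }r\to0 .
$$
The amplitude varies on the same scale as the phase, so decay of the Fourier transform of $\omega^x$ alone would not suffice.

For $K\in\cK_1$ let $a(K,n)=\sum_H\omega^0_K(H)^2$, summed over the hyperplanes $H$ orthogonal to $n$. If the scenery converges, let $\mu^x$ be any weak limit point on $\cK_1$ of the laws of $S_r$ under $\PP_x$.

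\begin{lem}\label{L-res}
Suppose the scenery converges, and let $x\in D$. If
\begin{equation}\label{nonres}
\int a(K,n)\,d\mu^x(K)=0,
\end{equation}
then $n$ is nonresonant at $x$. Condition \eqref{nonres} fails for at most countably many $n$.
\end{lem}

\begin{proof}
Let $|F|\le1$. For $R>1$ and $K\in\cK_1$ put
$$
\Phi_R(K)=\E_0\big[F(S_{1/R})\exp(iR\,\xi\cdot X_{T_{1/R}})\big],
$$
where the scenery is that of $K$. By Lemma \ref{L-stab}, $|\Phi_R|\in\cC$. The strong Markov property at $T_{Rr}$ and Brownian scaling give $|I(r)|\le\E_x|\Phi_R(S_{Rr})|$. Hence
\begin{equation}\label{everyR}
\limsup_{r\to0}|I(r)|\le\int|\Phi_R|\,d\mu^x\qquad\text{for every }R>1 .
\end{equation}
The limit law is the same for all $R$, so we may average in $R$. Fix $R_0>1$ and $\eta>0$, and let $J=[R_0,(1+\eta)R_0]$ and $Y=X_{T_{1/R_0}}$. By Lemma \ref{L-scale}, for $R\in J$,
$$
\big|\Phi_R(K)-\E_0[F(S_{1/R_0})e^{iR\xi\cdot Y}]\big|\le\varpi(\eta).
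$$
Let $Y'$ be an independent copy of $Y$. Expanding the square and integrating in $R$, we get
$$
\frac1{|J|}\int_J\big|\E_0[F(S_{1/R_0})e^{iR\xi\cdot Y}]\big|^2dR\le\E\min\Big\{1,\frac2{\eta R_0|\xi\cdot(Y-Y')|}\Big\}.
$$
As $R_0\to\infty$ we have $Y\to X_\tau$ almost surely, so the upper limit of the right side is at most $a(K,n)$. Average \eqref{everyR} over $J$, use the Cauchy--Schwarz inequality, and let $R_0\to\infty$. This gives
$$
\limsup_{r\to0}|I(r)|\le\varpi(\eta)+\int a(K,n)^{1/2}\,d\mu^x(K).
$$
The first assertion follows as $\eta\to0$.

Distinct hyperplanes meet in a polar set, so $\sum_H\omega^0_K(H)\le1$, the sum being over all hyperplanes. Thus $\sum_n\int a(K,n)\,d\mu^x\le2$ for every finite set of directions $n$. This proves the second assertion.
\end{proof}

\begin{lem}\label{L-ae}
Let $d\ge3$ and $x\in D$. Then almost every $n\in\Sp$ is nonresonant at $x$.
\end{lem}

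\begin{proof}
Constants here may depend on $x$. Let $G$ be the Green function of $D$ for the Laplacian, and let $r$ be small. If $X_{T_r}\in B(y,r)$, then by \eqref{escape} we have $X_\tau\in B(y,C_1r)$ with conditional probability at least $1/2$. Test the equation for $G(x,\cdot)$ with a cutoff function and use \eqref{mazya}. For $\delta(y)\le2r$ this gives
\begin{equation}\label{frost}
\PP_x(X_{T_r}\in B(y,r))\le Cr^{d-2}\sup_{B(y,2C_1r)}G(x,\cdot)\le Cr^{d-2+\alpha}.
\end{equation}
For $\delta(y)>2r$ the probability is zero.

Fix $F\in\cC$, $\eta\in(0,1)$ and $R>2$. Put $r_j=(1+\eta)^{-j}$ and
$$
f_j(\zeta)=\E_x\big[F(S_{r_j})e^{i\zeta\cdot X_{T_{r_j}}}\big],\qquad
M_j(n)=\sup\{|f_j(tn)|:R^{-1}\le tr_j\le R\}.
$$
Both $f_j$ and $\nabla f_j$ are Fourier transforms of measures dominated by a multiple of the law of $X_{T_{r_j}}$. Mollify these measures at a scale comparable to $r_j$. Plancherel's theorem and \eqref{frost} then give
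$$
\int_{|\zeta|\le R/r_j}(|f_j|^2+|\nabla f_j|^2)\,d\zeta\le Cr_j^{-d}\,r_j^{d-2+\alpha}.
$$
The Sobolev inequality on each ray and polar coordinates now yield
$$
\int_{\Sp}M_j(n)^2\,dn\le Cr_j^{d-1}r_j^{-2+\alpha}=Cr_j^{d-3+\alpha}.
$$
This is summable, so $M_j(n)\to0$ for almost every $n$.

Let $n$ be such a direction and $2/R\le|\xi|\le R/2$. For $r\in[r_{j+1},r_j]$, Lemma \ref{L-scale} gives $|I(r)-f_j(\xi/r)|\le\varpi(\eta)$. Hence $\limsup|I(r)|\le\varpi(\eta)$. To finish, let $F$ run through a countable dense subset of $\cC$, and let $R$ and $1/\eta$ run through the integers.
\end{proof}

\subsection{Dilute media}
Write $B_L=B(0,L)$. Let $\Psi$ be a smooth diffeomorphism of $\R^d$ that is the identity outside a compact subset of $B_L$, and let $f\in C_c^\infty(B_L)$. Set $\Psi^z(y)=z+\Psi(y-z)$ and $f^z=f(\cdot-z)$. For $K\in\cK$ with $\delta_K(0)>2L$ define
\begin{equation}\label{Theta}
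\Theta(K)=\int_{\R^d}\E_0\,f^z\big(X_{\tau(\Psi^zK)}\big)\,dz .
\end{equation}
Call the ball $B(z,L)$ \emph{active} if it meets $K$. If it is not active, then $\Psi^zK=K$ and $f^z=0$ on $K$. If it is active, the path contributes only if it reaches $\overline B(z,L)$ by time $\tau(K)$. Therefore
\begin{equation}\label{dom}
\big|\E_0f^z(X_{\tau(\Psi^zK)})\big|\le\|f\|_\infty\,\PP_0(z\in\mathcal S_L).
\end{equation}
By \eqref{sausage} and Lemma \ref{L-stab}, $\Theta$ is continuous on $\cK_t$ for every $t>2L$. No active ball is reached before time $T_t$, so
\begin{equation}\label{Theta-mart}
\Theta(K)=\E_0\,\Theta(K-X_{T_t}),\qquad 2L<t\le\delta_K(0).
\end{equation}

\begin{lem}\label{L-dilute}
Let $x\in D$. Suppose that, for some lattice, $u_\e(x)$ converges for every smooth symmetric $A$ and every smooth $g=g(y)$. Then $\Theta((D^c-x)/\e)$ converges as $\e\to0$.
\end{lem}

\begin{proof}
Constants here may depend on $\Psi$, $f$, $L$ and $\Lambda$. Let $N$ be large. Let $\Phi^z$ be the diffeomorphism that equals $\Psi^{z+\gamma}$ on $B(z+\gamma,L)$ for each $\gamma\in N\Lambda$, and is the identity elsewhere. Put
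$$
h^z=\sum_{\gamma\in N\Lambda}f^{z+\gamma},\qquad A^z=\det(D\Phi^z)\,\big((D\Phi^z)^TD\Phi^z\big)^{-1}.
$$
A function $v$ is harmonic if and only if $\operatorname{div}[A^z\nabla(v\circ\Phi^z)]=0$. In particular the periodic map $\Phi^z-\mathrm{id}$ is the corrector of $A^z$. The mean of $\det D\Phi^z$ is one, so $\widehat{A^z}=I$. Thus $A^z(N\cdot)$ is smooth, symmetric, $\Lambda$-periodic and admissible.

Write $K=D^c/\e$ and $y=x/\e$, and let $v^z(p)=\E_p\,h^z(X_{\tau(\Phi^zK)})$. Take the coefficients $A^z(\cdot/\e)$ and the data $(h^z\circ\Phi^z)(\cdot/\e)$. The corresponding solution in $D$ has the value $v^z(\Phi^z(y))$ at $x$. By the interior gradient estimate this is $v^z(y)+O(\e)$. The hypothesis and dominated convergence show that
$$
\Theta_N:=\int_{\R^d/N\Lambda}v^z(y)\,dz
$$
converges as $\e\to0$. It remains to prove that $|\Theta_N-\Theta(K-y)|\le CN^{-\alpha}$, uniformly for small $\e$.

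Folding the integral \eqref{Theta}, we see that this difference is the integral over $\R^d/N\Lambda$ of the $\PP_y$-expectation of
\begin{equation}\label{diff}
h^z(X_{\tau(\Phi^zK)})-\sum_{\gamma\in N\Lambda}f^{z+\gamma}(X_{\tau(\Psi^{z+\gamma}K)}).
\end{equation}
Let $\sigma$ be the first time the path meets the closure of an active ball $B(z+\gamma,L)$. Let $\gamma_0$ be the index of that ball, and let $p=X_\sigma$. If $\sigma>\tau(K)$, all terms in \eqref{diff} vanish. Otherwise we apply the strong Markov property at $\sigma$.

In $B(p,cN)$ the sets $\Phi^zK$ and $\Psi^{z+\gamma_0}K$ agree, and so do $h^z$ and $f^{z+\gamma_0}$. These sets come within distance $2L$ of $p$. By \eqref{escape}, the first term of \eqref{diff} and the term with $\gamma=\gamma_0$ have conditional expectations differing by at most $CN^{-\alpha}$.

The remaining terms are bounded by $\|f\|_\infty$ times the number of other active balls reached by time $\tau(K)$. To reach one, the path must first leave $B(p,cN)$. After that the expected number is at most $2$, because each covering ball in Lemma \ref{L-cover} meets at most one of them. These terms therefore also contribute at most $CN^{-\alpha}$.

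Finally, $\int_{\R^d/N\Lambda}\PP_y(\sigma\le\tau(K))\,dz\le\E_y|\mathcal S_L|\le C$, which completes the proof.
\end{proof}

\section{Proofs of the theorems}

We use two lemmas proved in the Appendix. Lemma \ref{L-transfer} replaces $\cL_1$ by the Laplacian away from the boundary. Lemma \ref{L-ice} constructs the absorbing cells.

\medskip
\noindent\textbf{Proof of Theorem \ref{T2}.}
Suppose that the directions of all nonzero $k\in\Lambda^*$ are nonresonant at $x$. Apply Lemma \ref{L-transfer} to $u_\e(\e\,\cdot)=u_{D^c/\e}$. With $r=M\e$, we get
$$
\big|u_\e(x)-\E_x\,U(MS_r,\,MX_{T_r}/r)\big|\le C\|g\|_\infty M^{-\beta}.
$$
The function $(K,z)\mapsto U(MK,z)$ is continuous on $\cK_1\times\T$. Its Fej\'er means in $z$ therefore converge uniformly. They have the form
$$
\overline U(MK)+\sum_{k\in\Lambda^*\setminus\{0\}}F_k(K)e^{2\pi ik\cdot z},
$$
where the sum is finite and the real and imaginary parts of $F_k$ lie in $\cC$. By nonresonance, the expectation of each term with $k\neq0$ tends to zero. Hence, in every dimension $d\ge2$,
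\begin{equation}\label{key}
\text{\eqref{asym} holds at $x$ if all directions of $\Lambda^*$ are nonresonant at $x$.}
\end{equation}
Now let $d\ge3$, and let $\cN$ be the set of directions that are resonant at some rational point of $D$. It is a null set by Lemma \ref{L-ae}. The functions $u_\e$ and the bounded harmonic functions $x\mapsto\E_x\overline U(MS_{M\e})$ are equicontinuous on compact sets. So \eqref{asym} extends to all $x\in D$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T1}.} Clearly (c) implies (b).

\medskip
\noindent\textbf{Sufficiency: (a) implies (c).}
Let $\cN$ be the set of $n$ for which \eqref{nonres} fails at some rational $x\in D$. It is countable by Lemma \ref{L-res}. Suppose $\Lambda$ avoids $\cN$, and first let $g=g(y)$. For each $M$, the quantity $\E_x\overline U(MS_r)$ converges as $r\to0$. Letting $M\to\infty$ in \eqref{key}, we see that $u_\e(x)$ converges at rational points. By equicontinuity the convergence is locally uniform, \eqref{asym} holds everywhere, and the limit is \eqref{limit}. It is harmonic, being a locally uniform limit of harmonic functions.

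By the maximum principle and the Stone--Weierstrass theorem, it remains to treat $g=\varphi(x)g_0(y)$. Let $w_\e$ be the solution with these data, and let $u_\e\to u_0$ be the solutions with data $g_0$. Apply \eqref{mazya} to $w_\e-\varphi(\xi)u_\e$, where $\xi\in\partial D$. It shows that every locally uniform limit point $w$ of $w_\e$ satisfies
\begin{equation}\label{slow}
w(y)-\varphi(y)u_0(y)\to0\quad\text{as }y\to\partial D.
\end{equation}
By the classical homogenization theorem \cite{JKO}, $w$ is harmonic. At most one harmonic function satisfies \eqref{slow}, so $w_\e$ converges.

\medskip
\noindent\textbf{Necessity: (b) implies (a).}
Fix $x\in D$ and $F\in\cC$ with $0\le F\le1$. Suppose that $\E_xF(S_r)$ converges along each of two sequences $\e_j,\e_j'\to0$. We must show that the limits agree.

\emph{Step 1: Two families of limit laws.}
Pass to a subsequence so that, for every integer $t\ge1$, the law of $tS_{t\e_j}$ converges weakly on $\cK_t$ to a measure $\mu_t$. Define $\mu_t'$ in the same way from $\e_j'$. The strong Markov property and Lemma \ref{L-stab} give the following consistency, and the same for $\mu'$:
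\begin{equation}\label{consist}
\text{if $K$ has law $\mu_t$ and $s<t$, then under $\PP_0$ the set $K-X_{T_s}$ has law $\mu_s$.}
\end{equation}
By \eqref{Theta-mart} we have $\Theta((D^c-x)/\e)=\E_x\Theta(tS_{t\e})$ for $t>2L$ and small $\e$. Lemma \ref{L-dilute} therefore gives, for all $\Psi$ and $f$ supported in $B_L$,
\begin{equation}\label{equalTheta}
\int\Theta\,d\mu_t=\int\Theta\,d\mu_t',\qquad t>2L.
\end{equation}

Fix $\ell\ge3$, and let $\sigma$ be the hitting time of $\overline B_\ell$. On the space $\mathcal X=\{(p,K)\in\partial B_\ell\times\cK:p\notin K\}$ define a measure $m$ by
$$
\int Q\,dm=\int_{\cK_t}\int_{\R^d}\one_{\{(K-z)\cap B_\ell\ne\emptyset\}}\,
\E_{-z}\big[Q(X_\sigma,K-z);\ \sigma<\tau(K-z)\big]\,dz\,d\mu_t(K).
$$
It is finite by \eqref{sausage}. By \eqref{consist} and the strong Markov property, it does not depend on the integer $t>2\ell$. Define $m'$ in the same way from $\mu_t'$.

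\emph{Step 2: Detecting a connected set.}
Let $V$ be a bounded connected open set, and let $f\in C_c^\infty(V)$. We claim that
\begin{equation}\label{detect}
\int f(p)\one_{\{K\cap V=\emptyset\}}\,dm=\int f(p)\one_{\{K\cap V=\emptyset\}}\,dm'.
\end{equation}
Choose $L$ with $V\cup B_\ell\subset B_L$, and $t>2L$. Let $\Psi^V_k$ and $\Psi_j^{\ell}$ be independent random diffeomorphisms given by Lemma \ref{L-ice} for $V$ and $B_\ell$. We use \eqref{equalTheta} with $\Psi=\Psi_j^\ell\circ\Psi_k^V$ and average over the finitely many values of $\Psi$. Then we let $j\to\infty$, and afterwards $k\to\infty$.

By \eqref{dom} it is enough to find the limit of the integrand. Only active balls contribute, and these lie at positive distance from the starting point. After a translation, we must therefore find the limit of the mean of $\E_yf(X_{\tau(\Psi K)})$ for fixed $K\in\cK$ and $y\notin\overline B_L$.

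Fix $K'=\Psi_k^VK$. If $K'\cap B_\ell=\emptyset$, then $\Psi_j^\ell K'=K'$. Suppose that $K'\cap B_\ell\ne\emptyset$. The sets $K'$ and $\Psi_j^\ell K'$ agree outside $B_\ell$. Hence $\tau(\Psi_j^\ell K')=\tau(K')$ if $\tau(K')<\sigma$, and $\tau(\Psi^\ell_jK')\ge\sigma$ otherwise. By Lemma \ref{L-ice}, with probability tending to one, $\tau(\Psi_j^\ell K')$ is smaller than the hitting time of $\overline B_{\ell-\eta}$. On $\{\sigma<\infty\}$ that time decreases to $\sigma$ as $\eta\to0$. It follows that $\tau(\Psi_j^\ell K')\to\tau(K')\wedge\sigma$ in probability. There are now two cases.

If $K\cap V\ne\emptyset$, the limit in $j$ is bounded by $\|f\|_\infty$ times the probability of reaching $\operatorname{supp}f$ by time $\tau(\Psi_k^VK)$. By Lemma \ref{L-ice}, the mean of this probability tends to zero as $k\to\infty$.

If $K\cap V=\emptyset$, then $K'=K$ and $f=0$ on $K$. The limit is then
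$$
\one_{\{K\cap B_\ell\ne\emptyset\}}\,\E_y[f(X_\sigma);\ \sigma<\tau(K)].
$$
Together, the two cases turn \eqref{equalTheta} into \eqref{detect}.

\emph{Step 3: Determining the visible component.}
Consider the sets
$$
\{(p,K)\in\mathcal X:\ p\in W,\ K\cap V=\emptyset\},
$$
where $W\subset V$ are finite unions of rational open boxes and $V$ is connected. By \eqref{detect}, $m$ and $m'$ agree on them. This countable family covers $\mathcal X$. It is closed under intersections, because $V_1\cup V_2$ is connected whenever $W_1\cap W_2\ne\emptyset$. So $m=m'$ on the $\sigma$-algebra it generates.

Two pairs lie in the same members of the family exactly when they have the same $p$ and the same $[K]_p$. By Blackwell's theorem \cite[III.26]{DM}, a countably generated $\sigma$-algebra of Borel sets in a standard Borel space contains every Borel set that is a union of its atoms. We conclude that
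\begin{equation}\label{mm}
\int Q\,dm=\int Q\,dm'
\end{equation}
for every bounded Borel function $Q$ that depends only on $p$ and $[K]_p$.

\emph{Step 4: Recovering the scenery.}
Choose $\chi\in C_c(B_1)$ with $\chi\ge0$ and $\int\chi=1$. Put
$$
Q(p,K)=\E_p\big[\chi(X_{T_1})F(K-X_{T_1})\big]\quad\text{if }\delta_K(p)\ge1,
$$
and $Q=0$ otherwise. Then \eqref{mm} applies.

To compute $\int Q\,dm$, let $K$ have law $\mu_t$ and start $X$ at the origin. Let $\sigma_z$ be the hitting time of $\overline B(z,\ell)$, and let $T^z$ be the first time from $\sigma_z$ on at which $\delta\le1$. By the strong Markov property, $\int Q\,dm$ is the expectation of
$$
\int\chi(X_{T^z}-z)\,F(K-X_{T^z})\,dz,
$$
where the integral is over those $z$ for which $B(z,\ell)$ meets $K$, $\sigma_z<\tau$ and $\delta(X_{\sigma_z})\ge1$.

If $\sigma_z\le T_1$, then $T^z=T_1$. Conversely, if $\chi(X_{T_1}-z)\ne0$, then $\sigma_z\le T_1$ and all three conditions hold. Hence the points $z$ with $\sigma_z\le T_1$ contribute exactly $\int F\,d\mu_1$, by \eqref{consist}.

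If $\sigma_z>T_1$, then $z\notin B(X_{T_1},\ell)$. Such a point contributes only if it lies in the set $\mathcal S_1$ of the path started at time $T_1$. By \eqref{sausage}, these points contribute at most $C\ell^{-\alpha}$.

The same computation applies to $m'$. So \eqref{mm} gives $|\int F\,d\mu_1-\int F\,d\mu_1'|\le C\ell^{-\alpha}$, with $C$ independent of $\ell$. Letting $\ell\to\infty$ proves (a). \qed

\medskip
Note that the proof of necessity works at each point $x$ separately. Note also that the proof of sufficiency applies to any lattice whose dual directions satisfy \eqref{nonres} for all $x$.

\medskip
\noindent\textbf{Proof of Theorem \ref{T3}.}
By \eqref{escape}, the variables $(X_{T_r}-X_\tau)/r$ are tight. We have
$$
S_r=\frac{D^c-X_\tau}r-\frac{X_{T_r}-X_\tau}r,\qquad \dist(0,S_r)=1 .
$$
Hence $S_r\to H_{n(X_\tau)}$ in probability, and the scenery converges. Since $a(H_{n'},n)=\one_{\{n'=\pm n\}}$, the hypothesis on $\Lambda$ is exactly \eqref{nonres}.

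Let $g=g(y)$ and $M'>M$. Lemma \ref{L-transfer} gives
\begin{equation}\label{half}
U(M'H_n,z)=\E_0\,U(MH_n,z+Y)+O(M^{-\beta}),
\end{equation}
where $Y$ is the point at which $X$ hits $\{y\cdot n=M'-M\}$. Averaging in $z$ shows that $\overline U(MH_n)$ converges, uniformly in $n$. Formula \eqref{limit} now gives the theorem for $g=g(y)$, and \eqref{slow} extends it to general $g$.

Finally, $|\E_0e^{2\pi ik\cdot Y}|=\exp(-2\pi(M'-M)|k-(k\cdot n)n|)$. Suppose that $n$ is parallel to no nonzero $k\in\Lambda^*$. Let $M'\to\infty$ and then $M\to\infty$ in \eqref{half}. We find that $U(M'H_n,z)\to\overline g(n)$ uniformly in $z$. Thus $\overline g(n)$ is the limit at infinity of the half-space solution. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T4}.}
First let $D=B\setminus E$. We write $\phi$ for any finite composition of the $\phi_i$, including the identity, and $e^{-t_\phi}$ for its ratio. Then $D\cap\phi(B)=\phi(D)$. We shall use the following fact:
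\begin{equation}\label{fund}
\begin{gathered}
\text{given $\eta>0$, there is a compact $Z\subset D$ such that every $y\in D$}\\
\text{with $\dist(y,\partial B)\ge\eta$ has the form $\phi(y')$, $y'\in Z$.}
\end{gathered}
\end{equation}
To see this, take a concentric ball $B'\Subset B$ that contains all these $y$ and all the $\phi_i(\overline B)$. Then choose the longest composition $\phi$ with $y\in\phi(B')$.

\emph{Step 1: Asymptotics of the scenery.}
On the event $X_\tau\in\partial B$, the scenery converges as in Theorem \ref{T3}. For $F\in\cC$ with $0\le F\le1$, put
$$
w(x,s)=\E_x\big[F(S_{e^{-s}});\ X_\tau\in E\big].
$$
This function is harmonic in $x$ on $\{\delta>e^{-s}\}$. It satisfies $0\le w\le\omega^x(E)$, and it is uniformly continuous in $s$ by Lemma \ref{L-scale}. We claim that
\begin{equation}\label{renewal}
w(x,s)-c(s)\,\omega^x(E)\to0\quad\text{as }s\to\infty
\end{equation}
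for some continuous $\mathbb G$-periodic function $c$.

Let $O$ be the neighbourhood of $E$ of radius $\frac14\dist(E,\partial B)$. A path $X$ started at $x\in O\setminus E$ stays in $O$ until time $\tau$ with probability at least $1-C\delta(x)^\alpha$. On that event, the scenery of $X$ at scale $e^{-s}$ and the scenery of $\phi(X)$ at scale $e^{-s-t_\phi}$ agree in a ball of radius comparable to $e^s$. Hence, uniformly in $\phi$ and in $x\in O$ with $\delta(x)\ge e^{-s}$,
\begin{equation}\label{selfsim}
|w(\phi x,s+t_\phi)-w(x,s)|\le C\delta(x)^\alpha+o(1)\quad\text{as }s\to\infty .
\end{equation}
Choose $s_j\in\mathbb G$ with $s_j\to\infty$, such that $w(x,s_j+s)\to\psi(x,s)$ locally uniformly on $D\times\R$. Then $\psi$ satisfies \eqref{selfsim} for all real $s$, without the term $o(1)$.

Fix $i$, let $h(x,s)=\pm(\psi(x,s+t_i)-\psi(x,s))$, and suppose that $b=\sup h>0$. A maximizing sequence stays away from $\partial B$. Use \eqref{fund} and apply Harnack's inequality to $b-h$. We obtain $\phi^{(j)}$ and $\sigma_j$ such that
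\begin{equation}\label{maxseq}
h(\phi^{(j)}x,\sigma_j)\to b\quad\text{for every }x\in D .
\end{equation}
Fix $x\in O\setminus E$ with $\delta(x)$ small. Apply \eqref{maxseq} at the points $\phi_i^kx$, and use \eqref{selfsim} for the maps $\phi^{(j)}\circ\phi_i^k$. For any $N$ and all large $j$, we get
$$
h(x,\sigma_j-t_{\phi^{(j)}}-kt_i)\ge b/2,\qquad k=1,\dots,N .
$$
The sum of the left sides telescopes and is at most one. This is impossible for large $N$. So $h\le0$ for both signs, and $\psi(x,\cdot)$ is $\mathbb G$-periodic.

For fixed $s$, let $c(s)=\sup\psi(\cdot,s)$. The argument for \eqref{maxseq} gives maps $\phi^{(j)}$ with $\psi(\phi^{(j)}x,s)\to c(s)$. Periodicity and \eqref{selfsim} then show that $\psi(x,s)=c(s)+O(\delta(x)^\alpha)$ near $E$. Thus $\psi(x,s)=c(s)\omega^x(E)$.

It remains to pass from the sequence $s_j$ to all large $s$. Let $t_*=\max t_i$. Fix a small $\rho>0$ and then a large $j$. For $s>s_j+t_*$ put $r=\rho e^{s_j-s}$. Every $y\in O$ with $\delta(y)=r$ can be written as $\phi(y')$, with
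$$
s_j\le s-t_\phi\le s_j+t_*,\qquad \rho e^{-t_*}\le\delta(y')\le\rho,\qquad y'\in O .
$$
(Choose $\phi$ so that $\phi(E)$ contains a point of $E$ nearest to $y$.) By \eqref{selfsim} and periodicity, $w(y,s)=c(s)+O(\rho^\alpha)+o(1)$ as $j\to\infty$, uniformly in $s$ and $y$. Consequently
$$
w(\cdot,s)-c(s)\omega^{(\cdot)}(E)=O(\rho^\alpha)+o(1)
$$
on all of $\{\delta=r\}$, since both terms are $O(r^\alpha)$ on the part near $\partial B$. The maximum principle extends this to $\{\delta>r\}$, and \eqref{renewal} follows.

\emph{Step 2: Proof of \textup{(a)} and \textup{(c)}.}
If $\mathbb G=\R$, then $c$ is constant. So the scenery converges. On functions in $\cC$, its limit is $\omega^x(E)\mu_E$ plus the contribution of the sphere, where $\mu_E$ does not depend on $x$. The sphere gives no resonant direction. It remains to check that no blow-up limit $K$ of $D^c$ at points of $E$ has a hyperplane of positive harmonic measure.

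Since $E$ lies in no hyperplane, there are $d+1$ balls centred on $E$ such that every hyperplane stays at distance at least $c_0>0$ from one of them. The part of $E$ in each ball has positive harmonic measure. For $E'\subset E$ we have $\omega^{\phi y'}(\phi E')\ge\omega^{y'}(E')$, because $\phi(D)\subset D$. With \eqref{fund}, this gives $c_1>0$ such that
$$
\omega^y\big(\{\xi:\dist(\xi,H)\ge c_1\delta(y)\}\big)\ge c_1
$$
for all $y\in O\setminus E$ and all hyperplanes $H$.

By Lemma \ref{L-stab} it follows that $\omega^p_K(H)\le1-c_1$ for all $p\notin K$. On the other hand, as $t\uparrow\tau$ the martingale $\omega_K^{X_t}(H)$ tends to one on the event $\{X_\tau\in H\}$. Hence $\omega_K^0(H)=0$, and \eqref{nonres} holds in all directions.

Part (a) now follows from \eqref{limit} and \eqref{slow}. The measure $\nu$ represents the positive functional $g\mapsto\lim_M\int\overline U(MK)\,d\mu_E$.

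For (c), Theorem \ref{T2} and \eqref{renewal} give continuous $\mathbb G$-periodic functions $P_M$ with
$$
\limsup_{\e\to0}|u_\e(x)-P_M(\log\e)|\le CM^{-\beta}.
$$
By periodicity the $P_M$ converge uniformly as $M\to\infty$. Their limit is $P$.

\emph{Step 3: Proof of \textup{(b)}.}
In the first case let $\Sigma=E$, and let $q>1$ be such that $\mathbb G=(\log q)\Z$. For the snowflake let $\Sigma=\partial D$ and $q=3$, and choose coordinates in which one side of the initial triangle is horizontal. Let $\mathcal M\subset\cK$ be the closed set of all subsequential limits of sequences $q^j(D^c-y_j)$ with $\dist(y_j,\Sigma)\to0$. Every $K\in\mathcal M$ has two properties:
\begin{itemize}
\item[(1)] $K^c$ is connected;
\item[(2)] in each open ball, $\partial K$ coincides with a translate of $q^l\Sigma$ for some $l\in\Z$.
\end{itemize}
For $E$, cut $q^jE$ into pieces $q^j\phi(E)$ whose sizes are comparable to a large multiple of the radius of the ball. The ball meets at most one piece, and that piece is a translate of $q^lE$ with $l$ in a finite set. This gives (2). Then $K$ is totally disconnected, which gives (1).

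The snowflake is a uniform domain. So (1) holds, and $\partial K$ is the limit of the rescaled boundaries. The curve $3^j\Sigma$ consists of unit Koch arcs erected on the edges of a triangular lattice. Up to lattice translations, only finitely many patterns occur in a ball of given radius. This gives (2).

For a closed set $Y$, let $\mathcal V(Y)$ be the set of values of the last coordinate at its local maxima on $Y$. This set is countable, since each value is the maximum over a rational ball.

Every nonempty relatively open subset of $\Sigma$ contains local maxima at two different heights. For $E$ these are the tops of small pieces $\phi(E)$. For the snowflake they are the apexes of small arcs pointing upwards. In both cases such points are dense in $\Sigma$, and no open part of $\Sigma$ is horizontal.

By (2), for $K\in\mathcal M$ the set $\mathcal V(\partial K)-\mathcal V(\partial K)$ therefore contains a nonzero number, and it lies in the countable set
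$$
W=\bigcup_{l\in\Z}q^l\big(\mathcal V(\Sigma)-\mathcal V(\Sigma)\big).
$$
Choose $\theta>0$ with $W\cap\theta W=\{0\}$. Then $\mathcal M$ is disjoint from $\theta\mathcal M$, and it contains no half-space.

By (1) and Urysohn's lemma, there is $F\in\cC$ that equals $1$ on $\mathcal M\cap\cK_1$ and vanishes on $\theta\mathcal M\cap\cK_1$ and on all $H_n$. Then $\E_xF(S_r)$ tends to $\omega^x(\Sigma)>0$ along $r=q^{-j}$, and to $0$ along $r=q^{-j}/\theta$. The scenery does not converge at any $x$, and the necessity part of Theorem \ref{T1} gives (b). \qed

\section{Appendix: PDE tools}

The first lemma is a scale-invariant form of interior homogenization. Related estimates under the capacity density condition, for non-oscillating data, are in \cite{Ha}.

\begin{lem}\label{L-transfer}
Let $K\in\cK$, and let $\cL_1u=0$ and $|u|\le1$ in $K^c$. If $1\le M\le\delta(y)$, then
$$
|u(y)-\E_y\,u(X_{T_M})|\le CM^{-\beta},
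$$
where $C$ and $\beta>0$ depend only on $d,\lambda,\kappa,\Lambda$.
\end{lem}

\begin{proof}
We may assume that $M$ is large. Let $\chi_k\in H^1(\T)$ be the correctors of $A^T$. Let $\sigma_k\in H^1(\T)$ be the skew-symmetric flux correctors, so that
$$
A^T(e_k+\nabla\chi_k)=\widehat A^Te_k+\operatorname{div}\sigma_k ;
$$
see \cite{JKO}. For $f\in C_c^\infty(K^c)$, test the equation with $f+\chi_k\partial_kf$. The field $\operatorname{div}(\sigma_k\partial_kf)$ is divergence free, and the skew part of $\widehat A$ does not contribute. Hence
$$
\Big|\int\nabla u\cdot\nabla f\Big|\le C\int|\nabla u|\,(|\chi|+|\sigma|)\,|\nabla^2f| .
$$
Let $\psi$ be smooth and supported in $\overline B_2$, and write $\psi_\rho=\rho^{-d}\psi(\cdot/\rho)$. The last estimate and Caccioppoli's inequality give
\begin{equation}\label{mollif}
|\Delta(u*\psi_\rho)|\le C_\psi\,\rho^{-3}\quad\text{on }\{\delta\ge4\rho\},\qquad\rho\ge1 .
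\end{equation}

Fix a radial mollifier $\varphi$ supported in $B_1$, and let $u_j=u*\varphi_{2^j}$ for $j\ge0$. The function $\varphi_2-\varphi$ is radial with mean zero. It therefore equals $\Delta\psi$ for a smooth $\psi$ supported in $\overline B_2$. Thus $u_{j+1}-u_j=4^j\Delta(u*\psi_{2^j})$. Applying \eqref{mollif} to $\varphi$, and to $\psi$ and its derivatives, we get on $\{\delta\ge2^{j+2}\}$
\begin{equation}\label{dyadic}
|\Delta u_j|\le C2^{-3j},\qquad|\nabla^l(u_{j+1}-u_j)|\le C2^{-j(1+l)},\quad l=0,1,2 .
\end{equation}

Take a smooth partition of unity $\{\zeta_j\}$ on $K^c$ with $\operatorname{supp}\zeta_j\subset\{2^{j+2}<\delta<2^{j+5}\}$ and $|\nabla^l\zeta_j|\le C2^{-jl}$. On $\{\delta\ge M\}$ set $\tilde u=\sum\zeta_ju_j$. Near a point of $\operatorname{supp}\zeta_i$ we can write $\tilde u=u_i+\sum_j\zeta_j(u_j-u_i)$. So \eqref{dyadic} gives $|\Delta\tilde u|\le C\delta^{-3}$.

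Next choose $i$ with $2^i$ comparable to $\delta^{1/2}$. The De Giorgi--Nash estimate gives $|u-u_i|\le C\delta^{-\alpha/2}$, and \eqref{dyadic} gives $|u_i-\tilde u|\le C\delta^{-1/2}$. Hence $|u-\tilde u|\le CM^{-\alpha/2}$ on $\{\delta\ge M\}$.

Finally, by It\^o's formula and \eqref{time},
$$
|\tilde u(y)-\E_y\tilde u(X_{T_M})|\le C\,\E_y\int_0^{T_M}\delta(X_t)^{-3}dt\le C\sum_{j\ge0}(2^jM)^{-3}(2^{j+1}M)^2\le\frac CM .
$$
The lemma follows with $\beta=\alpha/2$.
\end{proof}

In the second lemma it is essential that the diffeomorphisms do not depend on $K$.

\begin{lem}\label{L-ice}
Let $V$ be a bounded connected open set. There are random smooth diffeomorphisms $\Psi_k$, each taking finitely many values and equal to the identity outside a compact subset of $V$, with the following property. Suppose that $K$ satisfies \eqref{cdc} with some constant and meets $V$. Then for every compact $Z\subset V$ and every $y\notin V$, the mean of
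$$
\PP_y\big(X\text{ reaches }Z\text{ by time }\tau(\Psi_kK)\big)
$$
tends to zero as $k\to\infty$.
\end{lem}

\begin{proof}
Let $h=2^{-k}$. Take the grid of cubes of side $h$, shifted by $\frac jkh(1,\dots,1)$, where $j$ is uniformly distributed on $\{1,\dots,k\}$. Let $Q_1,\dots,Q_n$ be the closed cubes of this grid contained in $V$. Let $Q_i'$ be the concentric closed cubes of side $(1-1/k)h$.

Choose a uniformly random permutation $\pi$. Let $\Psi_k$ be a diffeomorphism, compactly supported in $V$, that translates each $Q_i'$ onto $Q'_{\pi(i)}$. Such a map exists because $V$ is connected and $d\ge2$. One contracts the $Q_i'$ to tiny cubes, moves these one at a time along paths avoiding the others, and expands them again.

The set $K\cap V$ has positive capacity. So it carries a compactly supported probability measure $\nu\in H^{-1}(\R^d)$. Let $\nu_k$ be the image under $\Psi_k$ of the restriction of $\nu$ to $\bigcup Q_i'$. It is supported in $\Psi_kK$, and its expected mass is at least $1-d/k$ for large $k$. Let $\lambda_V$ be normalized Lebesgue measure on $V$. We claim that
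\begin{equation}\label{energy}
\E\|\nu_k-\lambda_V\|_{H^{-1}}^2\to0 .
\end{equation}

Let $\mathcal G$ be the kernel of $(1-\Delta)^{-1}$, so that $0<\mathcal G(y)\le C|y|^{1-d}$. Separate the pairs of points that come from the same cube. Given the shift, this yields
$$
\E\|\nu_k\|_{H^{-1}}^2\le\iint_{|y-y'|\le h\sqrt d}\mathcal G(y-y')\,d\nu\,d\nu+\frac1{n(n-1)}\sum_{a\ne b}\ \sup_{y\in Q_a',\,y'\in Q_b'}\mathcal G(y-y').
$$
The first term tends to zero because $\nu$ has finite energy. In the second, adjacent cubes contribute at most $Ch^d(h/k)^{1-d}$, which tends to zero. The other pairs form a Riemann sum that converges to $\|\lambda_V\|^2_{H^{-1}}$ by dominated convergence. Since $\mathcal G*\lambda_V$ is continuous, we also have $\E\langle\nu_k,\lambda_V\rangle_{H^{-1}}\to\|\lambda_V\|_{H^{-1}}^2$. This proves \eqref{energy}.

Let $V'=V\setminus Z$. For $p\in V'$, let $v_k(p)$ be the probability that $X$, started at $p$, leaves $V'$ by time $\tau(\Psi_kK)$. The function $v_k$ is continuous and subharmonic in $V'$, takes values in $[0,1]$, and vanishes on $\Psi_kK\cap V'$. For $0\le\zeta\in C_c^\infty(V')$, Caccioppoli's inequality bounds $\|\zeta v_k\|_{H^1}$ by a constant depending only on $\zeta$. Therefore
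$$
\int\zeta v_k\,d\lambda_V=\int\zeta v_k\,d(\lambda_V-\nu_k)\le C_\zeta\|\lambda_V-\nu_k\|_{H^{-1}} .
$$
By \eqref{energy} and the sub-mean value property, the mean of $\sup_{Z'}v_k$ tends to zero for every compact $Z'\subset V'$.

Take $Z'=\{p:\dist(p,Z)=\eta\}$ with $\eta$ small. A path from $y$ to $Z$ must cross $Z'$ and then leave $V'$. The strong Markov property completes the proof.
\end{proof}

\section{Further Horizon}

We close with some questions that the proofs above leave open.

\subsection{Rates}
Lemma \ref{L-transfer} is quantitative, and so is the proof of Lemma \ref{L-ae}. A rate in Theorem \ref{T1} would also need a rate for the convergence of the scenery. For self-similar sets, this should depend on Diophantine properties of the ratios $t_i/t_j$.

\subsection{Exceptional lattices}
Rational faces of a polyhedron show that some lattices must be excluded in Theorem \ref{T1}(c). We have not characterized the pairs $(D,\Lambda)$ for which \eqref{nonres} fails and the solutions nevertheless converge. We have also not proved a planar version of Theorem \ref{T2}, since the series in Lemma \ref{L-ae} need not converge when $d=2$.

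\subsection{Other boundaries}
Theorem \ref{T1} reduces homogenization in a given domain to a question about its harmonic measure. It would be interesting to decide this question for hyperbolic Julia sets and for random curves such as SLE. We expect the scenery to converge in typical cases.

\subsection{Thin complements and systems}
Without \eqref{cdc}, the sceneries must be compactified by capacitary measures, and these depend on the operator. For systems the maximum principle and Brownian motion are both unavailable. Each case would need a different notion of scenery.

\end{document}
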